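# Optimal Sample Reuse under Adaptively Chosen Estimators

Claude

*Autonomous unpublished manuscript*

## Abstract

A single sample is often used for many analyses, each chosen after the results of earlier ones are known. Suppose each of $k$ such analyses is an arbitrary estimator that would be reliable on $m$ fresh records, and each record has $d$ bits. For large $k$, the best available guarantee, due to Feldman and Steinke, needs about $m^{3/2}\sqrt d\,\log k$ records. We show that $m\sqrt d\,\log k$ records suffice, up to factors polylogarithmic in $m$ and $d$. Together with a matching lower bound, this determines the sample complexity to be $m\min\{\sqrt k,\sqrt d\}$ up to logarithmic factors. Our procedure splits the sample into subsets, reweights the artificial samples that each subset can generate, and averages the resulting estimates. The main tool is a reverse hypercontractive inequality showing that reweighting can repair a subset about which much information has been disclosed. For populations with a bounded density, the whole cost of adaptivity is polylogarithmic. On unrestricted domains, the same argument improves the known bounds for nonlinear statistics of low sensitivity.

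## 1 Introduction

Standard errors and confidence statements are derived for an estimator that is fixed before the data are seen. In practice, analysts choose the next model, subgroup or test in light of earlier results. The chosen estimator then depends on the sample, and its usual guarantees can fail. Dwork et al. (2015) and Hardt and Ullman (2014) formalized the problem by placing a procedure between the analyst and the data. They asked how many records it needs to answer $k$ adaptively chosen questions about the population.

Most of this literature concerns population means of bounded functions, called statistical queries. Our interest is in arbitrary estimators, such as a fitted regression coefficient, a posterior mean or a cross-validated risk. We want each answer to be as reliable as the estimator would be on $m$ fresh records.

Feldman and Steinke (2017) gave two procedures for this task. Ignoring logarithmic factors, the first uses $m\sqrt k$ records; see also Blanc (2023). The second allows exponentially many estimators when records have $d$ bits, and uses $m^{3/2}\sqrt d$ records. For a sample mean with error $\alpha=m^{-1/2}$, this is the $\sqrt d/\alpha^3$ bound of Bassily et al. (2016). Gribelyuk et al. (2026) recently improved the bound for means to $\sqrt d/\alpha^2$, matching a lower bound of Lyu and Talwar (2025). Their method relies on the linearity of a mean. It applies to a general estimator by treating a block of $m$ records as one observation with $md$ bits, which again costs $m^{3/2}\sqrt d$ records. To our knowledge, it has remained open whether general estimators need the extra factor $\sqrt m$. We prove that they do not.

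The construction has three parts. First, we divide the records into a logarithmic number of levels, and divide each level into about $\sqrt d$ subsets of size $2m$. Second, each subset defines a distribution on artificial samples of size $m$, which we reweight by an exponential tilt. Third, we average the subset estimates within each level and adjust the tilts until neighboring levels agree. Adjusting neighboring levels against each other is due to Gribelyuk et al. (2026), and stabilizing an arbitrary statistic by aggregating over subsets is due to Nissim et al. (2007). The new ingredient is the distribution attached to each subset, together with an inequality that bounds the cost of repairing it.

## 2 Motivating Problem: A Shared Microdata File

Consider an agency that holds a file of $n$ records and runs estimators submitted by researchers. The results are published, and later submissions build on them. The agency does not control which estimators are submitted and cannot assume that they are smooth or insensitive to single records.

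Suppose an estimator has error of order $m^{-r}$ on $m$ fresh records, and that $d$ and $\log k$ are polylogarithmic in $n$. A procedure that needs $m^{3/2}$ records delivers error of order $n^{-2r/3}$, up to logarithms. A root-$n$ estimator is thereby reduced to the rate $n^{-1/3}$. A procedure that needs nearly $m$ records preserves the rate $n^{-r}$. The exponent of $m$ therefore decides whether sharing the file changes rates of convergence.

Section 3 describes the procedure. Section 4 states its accuracy guarantees and the lower bound, in terms of expectations of bounded functions of $m$ records. Section 5 translates these into guarantees for estimators, and Section 6 discusses what remains unresolved. All proofs are in the Appendix.

## 3 Generalizing Sample Reweighting

### 3.1 Preliminaries: Exponential Tilting

Records take values in a measurable space $\mathcal X$ and have an unknown distribution $P$. We write $\mu f=\int f\,d\mu$, and logarithms are natural unless a base is shown. A *query of order $m$* is a measurable function $f:\mathcal X^m\to[0,1]$, and its population value is $P^mf$. For example, the query $1\{\phi\le v\}$ asks for the sampling distribution function of an estimator $\phi$ at $v$.

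For a probability measure $\mu$ and a bounded function $H$, define the tilted mean
$$\mu[f;H]=\frac{\mu(fe^H)}{\mu e^H}.$$
Hoeffding's lemma gives, for every real $b$,
$$\log\mu e^{H+bf}-\log\mu e^H\le b\,\mu[f;H]+b^2/8. \tag{1}$$

The multiplicative weights procedure of Hardt and Rothblum (2010) answers queries from a tilted reference measure. It consults the data only to decide when the tilt needs correction. If records have $d$ bits, then order $md$ corrections may be needed on $\mathcal X^m$. Keeping a holdout sample unbiased through that many corrections by differential privacy takes about $\sqrt{md}$ blocks of $m$ records. This accounts for the bound $m^{3/2}\sqrt d$.

### 3.2 Preliminaries: Recombining a Subset

We allow the holdout data to become biased and then correct them. Fix a known probability measure $P_0$ on $\mathcal X$ and a small number $\zeta>0$. Arrange a subset of $2m$ records in pairs, $x=(x_{i1},x_{i2})_{i=1}^m$, and define its *recombination measure* on $\mathcal X^m$ by
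$$\Pi_x=\bigotimes_{i=1}^m\left\{\frac{1-\zeta}{2}\,(\delta_{x_{i1}}+\delta_{x_{i2}})+\zeta P_0\right\}. \tag{2}$$
A draw from $\Pi_x$ takes one member of each pair, except that it occasionally substitutes a draw from $P_0$. Tilting the choices within pairs can offset a mild bias spread over many records. Tilting toward the substitutes can restore parts of the population that are missing from the subset.

### 3.3 The Recombination Ladder

The procedure uses integers $J,M$ and positive numbers $\tau,\lambda,\zeta$, specified in Section 4.2. Split $2mMJ$ records into disjoint subsets $x^{j\ell}$ of size $2m$, indexed by a level $j=1,\dots,J$ and by $\ell=1,\dots,M$. Maintain functions $H_0,\dots,H_J$ on $\mathcal X^m$, which start at zero and persist across queries. For the current query $f$, the estimates at the various levels are
$$u_0=P_0^m[f;H_0],\qquad u_j=\frac1M\sum_{\ell=1}^M\Pi_{x^{j\ell}}[f;H_j]\quad(j=1,\dots,J). \tag{3}$$

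The query is answered by repeating the following *sweep*.

1. Compute the estimates (3).
2. Visit the pairs $(j,\sigma)$, with $0\le j<J$ and $\sigma\in\{-1,1\}$, in a fixed order. For each pair put $g=\sigma(u_{j+1}-u_j)$ and toss a new coin with probability of heads
$$\frac{1}{1+e^{(\tau-g)/\lambda}}. \tag{4}$$
At the first head, make a *correction of type $j$*,
$$H_j\leftarrow H_j+\sigma\tau f,\qquad H_{j+1}\leftarrow H_{j+1}-\sigma\tau f/2, \tag{5}$$
and begin a new sweep.
3. If no head occurs, report $u_0$.

Let $B_j$ count the corrections of type $j$ over all queries, and let $W=\sum_j2^jB_j$. If a correction makes $W\ge2^J$, the procedure *halts* and reports $1/2$ from then on.

When no useful reference measure is known, we use a *scalar version*. Here $P_0$ is an arbitrary probability measure, and level $0$ keeps a number $h_t$ for each query $t$ in place of $H_0$. This number starts at zero, the estimate is $u_0=e^{h_t}/(1+e^{h_t})$, and a correction of type $0$ adds $\sigma\tau$ to $h_t$. The other levels are unchanged.

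## 4 Accuracy of the Recombination Ladder

### 4.1 Setup

An analyst submits queries $f_1,\dots,f_k$ and receives the answer $a_t$ before choosing $f_{t+1}$. For $\alpha,\beta\in(0,1/2]$, a procedure is *$(\alpha,\beta)$-accurate* if
$$\Pr\Big\{\max_{t\le k}|a_t-P^mf_t|>\alpha\Big\}\le\beta$$
for every population and analyst under consideration. The probability is over the sample and all randomization. We impose no computational restrictions. The letters $C$ and $c$ denote positive absolute constants whose values may change.

### 4.2 Tuning Constants

The first version of the procedure depends on a number $d$, and the scalar version on a number $s$. Both are defined in the conditions below. Put $K=md$ for the first version and $K=k$ for the scalar version. Let $J$ be the least positive integer with
$$2^J\ge\frac{64(J+1)^2(K+2)}{\alpha^2\beta}, \tag{6}$$
and set
$$\tau=\frac{\alpha}{2(J+1)},\qquad N=2(J+1)(k+2^J),\qquad \lambda=\frac{\tau}{2\log(2^JN)},\qquad \zeta=\frac{1}{6m2^J}.$$
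Put $R=d$ for the first version and $R=\tau2^J/s$ for the scalar version. Finally, set
$$D=R+\log(1/\zeta),\qquad M=\left\lceil\frac{51\sqrt D}{\lambda\tau}\right\rceil. \tag{7}$$

### 4.3 Main Results

We always assume the first two of the following conditions. The last two are alternatives.

**(A1) (Sampling)** The records are independent with common distribution $P$.

**(A2) (Adaptive choice)** Each query has order $m$. It may depend arbitrarily on $P$, on earlier answers, and on randomization independent of the sample and of the procedure's coins.

**(A3) (Domination)** $P\le e^dP_0$ for a known probability measure $P_0$ and a known $d\ge1$.

**(A4) (Bounded influence)** For a known $s\ge1$, changing one argument of any query changes its value by at most $1/s$.

Every distribution on $\{0,1\}^d$ satisfies (A3) with $P_0$ uniform. So does every density on a unit cube that is bounded by $e^d$, whatever the dimension of the cube. Huh (2026) studies statistical queries under a related density condition. Condition (A3) places no restriction on the queries, while (A4) places none on the population.

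**Theorem 4.1.** *Suppose (A1)–(A3) hold, and let $L=\log\{md/(\alpha\beta)\}$. The recombination ladder is $(\alpha,\beta)$-accurate for $k$ queries and uses at most*
$$C\,\frac{m\sqrt{d+L}\,(\log k+L)\,L^3}{\alpha^2}$$
*records.*

For $k$ queries fixed in advance, averaging over disjoint blocks uses order $m\alpha^{-2}\log(k/\beta)$ records. Adaptivity multiplies this by $\sqrt d$ and a power of $L$.

The reason for the factor $\sqrt d$ is as follows, ignoring logarithms and taking $\alpha$ constant. One subset can move an average in (3) by at most $1/M$. Hence $B$ corrections disclose about $B/M^2$ units of information about that subset. Lemma D.2 implies that each unit can be repaired with about $d$ further corrections. The process contracts as soon as $M^2$ is large compared with $d$. The $md$ corrections needed at level $0$ affect only the number of levels.

The next result shows that the product $m\sqrt d$ is necessary. It follows by a short reduction from the bound of Steinke and Ullman (2015) for $m=1$.

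**Theorem 4.2.** *Let $\mathcal X=\{0,1\}^d$ and $\min\{k,d\}\ge C$. Every procedure that is $(1/20,1/20)$-accurate for $k$ queries of order $m$, for all distributions on $\mathcal X$, uses at least $c\,m\min\{\sqrt k,\sqrt d\}$ records.*

In the regime of many queries, the factors $\alpha^{-2}$ and $\log k$ of Theorem 4.1 are needed already for $m=1$, up to a factor $\log(1/\alpha)$ (Lyu and Talwar, 2025).

The proof of Theorem 4.1 uses domination at levels $j\ge1$ only to compare $P_0e^h$ with $Pe^h$. That comparison also holds when $h$ has small oscillation, which gives a result on unrestricted domains.

**Theorem 4.3.** *Suppose (A1), (A2) and (A4) hold, and let $L=\log\{mk/(\alpha\beta)\}$. The scalar version is $(\alpha,\beta)$-accurate for $k$ queries and uses at most*
$$C\,\frac{mL^{9/2}}{\alpha^2}\left(1+\sqrt{\frac{k}{s\alpha\beta}}\right)$$
*records.*

At constant accuracy and confidence, $s$ adaptive queries of influence $1/s$ therefore need only $m$ records times a polylogarithmic factor. We do not claim that the dependence on $s$ is optimal.

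## 5 Application to Estimators

### 5.1 Arbitrary Estimators

Let $\phi:\mathcal X^m\to\mathcal T$ be an estimator whose values are recorded in a finite set $\mathcal T\subset\mathbb R$, with $|\mathcal T|\ge2$. Following Feldman and Steinke (2017), call $v$ an *interquartile answer* if
$$P^m(\phi\le v)>1/4\qquad\text{and}\qquad P^m(\phi\ge v)>1/4.$$
Such an answer lies in every interval that contains $\phi$ with probability at least $3/4$. It therefore inherits any error bound that the estimator satisfies with that probability on fresh data.

**Corollary 5.1.** *Under (A1) and (A3), there is a procedure that, with probability at least $1-\beta$, gives interquartile answers to all of $k$ adaptively chosen estimators. It uses at most*
$$C\,m\sqrt{d+L}\;\{\log(k\log_2|\mathcal T|)+L\}\,L^3$$
*records, where $L=\log(8md/\beta)$. Conversely, let $\mathcal X=\{0,1\}^d$, $\mathcal T=\{0,0.01,\dots,1\}$, $\beta=1/20$ and $\min\{m,k,d\}\ge C$. Then every such procedure uses at least $c\,m\min\{\sqrt k,\sqrt d\}$ records.*

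Feldman and Steinke (2017) show that $O\{m\sqrt{k\log(1/\beta)}\log(k|\mathcal T|/\beta)\}$ records also suffice. Choosing the better of the two procedures, the sample complexity for adaptively chosen estimators on $d$-bit records is
$$m\min\{\sqrt k,\sqrt d\},$$
up to factors polylogarithmic in $m,k,d$ and $|\mathcal T|$. In the setting of Section 2, every estimator keeps its rate of convergence up to logarithms.

### 5.2 Low-Sensitivity Statistics

A statistic $\phi:\mathcal X^m\to[0,1]$ has *low sensitivity* if changing one record changes it by at most $1/m$. The minimum empirical risk over a class of $[0,1]$-valued losses is an example.

**Corollary 5.2.** *Let $0<\delta\le1/2$ and $m_*=\max\{m,\delta^{-2}\}$. Under (A1) alone, the expectations of $k$ adaptively chosen low-sensitivity statistics of $m$ records can all be estimated within $2\delta$, with probability at least $19/20$, from*
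$$C\big(m_*+\sqrt{km_*/\delta}\big)\log^5(2m_*k)$$
*records.*

For $m\le\delta^{-2}$, this is $\delta^{-2}+\sqrt k\,\delta^{-3/2}$ up to logarithms. The corresponding bounds of Bassily et al. (2016) and Feldman and Steinke (2017) are $\sqrt k\,\delta^{-2}$. For linear statistics, Gribelyuk et al. (2026) obtain the smaller bound $\delta^{-2}+\sqrt k\,\delta^{-1}$.

## 6 Concluding Remarks

We have determined, up to logarithms, how many records are needed to answer adaptively chosen estimators on a bounded domain. The cost of adaptivity is a factor $\min\{\sqrt k,\sqrt d\}$, regardless of the form of the estimators or the number of records they require.

The result concerns sample size. Evaluating (3) directly takes time exponential in $m$, and efficient procedures face cryptographic obstacles even for $m=1$ (Hardt and Ullman, 2014; Steinke and Ullman, 2015). We also make no claim of differential privacy. Two questions left open are the correct power of $L$ in Theorem 4.1, and whether $\sqrt{k/s}$ in Theorem 4.3 can be replaced by $\sqrt k/s$.

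## Appendix A Proof of Theorems 4.1 and 4.3

Fix $P$. By conditioning on the analyst's randomization, we may assume that the analyst is deterministic. Write $\theta=P^mf$ for the population value of the current query.

**An augmented experiment.** For the analysis, append the two comparisons $(J,\pm1)$ to each sweep, with $u_{J+1}=\theta$. A correction of type $J$ changes only $H_J$, as in (5). It adds $2^J$ to $W$ and so causes a halt. Couple this experiment with the actual procedure by using the same coins for $j<J$. If the augmented experiment does not halt, the two give identical answers. From now on we work in the augmented experiment.

There are at most $2^J$ corrections. Every sweep ends with a correction or an answer, so at most $N$ coins are tossed. Let $T$ be the string of their outcomes. The estimate $u_0$ involves the data only through previous outcomes. Therefore each prefix of $T$ determines the queries, answers and tilts so far, as well as the next comparison. In particular, the tilts range over a finite set of bounded functions. Under (A4), changing one argument of any $H_j$, $j\ge1$, changes its value by at most $2^J\tau/s=R$.

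**A potential.** For $j\ge1$, define
$$Z_j=\frac1M\sum_{\ell=1}^M\log\Pi_{x^{j\ell}}e^{H_j}-P^mH_j.$$
Under (A3), put $Z_0=\log P_0^me^{H_0}-P^mH_0$. Domination and Jensen's inequality give $Z_0\ge-md$. For the scalar version, put
$$Z_0=\sum_t\left\{\log\frac{1+e^{h_t}}2-h_t\,P^mf_t\right\},$$
summing over the queries received so far. Each term is at least $-\log2$. Thus $Z_0\ge-K$ in both cases.

Let $\Phi=\sum_{j=0}^J2^jZ_j$. This potential starts at zero and changes only at corrections. Below, expectations refer to final values.

**Upper bound on the potential.** Consider a correction from the comparison $(j,\sigma)$, with gap $g=\sigma(u_{j+1}-u_j)$. By (1),
$$\Delta Z_j\le\sigma\tau(u_j-\theta)+\frac{\tau^2}8,\qquad \Delta Z_{j+1}\le-\frac{\sigma\tau}2(u_{j+1}-\theta)+\frac{\tau^2}{32}.$$
For scalar level $0$, the first inequality is (1) for the uniform measure on $\{0,1\}$. For $j=J$, the second holds with the convention $Z_{J+1}=0$. The terms in $\theta$ cancel after weighting, so
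$$\Delta\Phi\le2^j(-\tau g+\tau^2/4).$$

If $g\ge\tau/2$, this is at most $-2^j\tau^2/4$. Call the correction *spurious* otherwise. Since $g\ge-1$ and $\tau\le1/8$, a spurious correction has $\Delta\Phi\le-2^j\tau^2/4+2^J$. By (4), each toss produces a spurious correction with conditional probability at most $e^{-\tau/(2\lambda)}=1/(2^JN)$. Summing over the tosses gives
$$E\Phi\le-\frac{\tau^2}4EW+1. \tag{8}$$

**Lower bound on the potential.** Put $\rho=1/(54D)$ and $\varepsilon=1/(M\lambda)$. By (7), $\varepsilon\le\tau/(51\sqrt D)\le1$. Fix a subset $x=x^{j\ell}$ and define
$$F(x,T)=P^mH_j-\log\Pi_xe^{H_j},$$
where $H_j$ is the final tilt determined by $T$.

Let $T'$ be the outcome string of an experiment in which this subset is replaced by an independent copy. Then $T'$ is independent of $x$. Applying Lemma D.2 conditionally on $T'$ gives
$$\log Ee^{\rho F(x,T')}\le3\rho m\zeta.$$
We now change measure, as in Russo and Zou (2016) and Xu and Raginsky (2017). The Donsker–Varadhan inequality states that $\mu G\le\mathrm{KL}(\mu\|\nu)+\log\nu e^G$ for bounded $G$. Apply it to $G=\rho F$ and the laws of $(x,T)$ and $(x,T')$. Together with Lemma D.3, it gives
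$$EF(x,T)\le108D\varepsilon^2E(B_{j-1}+B_j)+3m\zeta.$$
Averaging over $\ell$ gives the same bound for $-EZ_j$. Moreover,
$$\sum_{j=1}^J2^j(B_{j-1}+B_j)\le3W,\qquad 324D\varepsilon^2\le\frac{\tau^2}8,\qquad 3m\zeta\sum_{j=1}^J2^j\le1.$$
Consequently,
$$E\Phi\ge-K-\frac{\tau^2}8EW-1. \tag{9}$$

**Accuracy.** Combining (8), (9) and (6),
$$EW\le\frac{8(K+2)}{\tau^2}\le\frac\beta2\,2^J.$$
By Markov's inequality, the experiment halts with probability at most $\beta/2$.

A toss with $g>2\tau$ lands tails with conditional probability at most $e^{-\tau/\lambda}$. The probability that this ever happens is at most $N(2^JN)^{-2}\le\beta/2$.

Outside these two events, each query ends with a sweep in which $|u_{j+1}-u_j|\le2\tau$ for every $j=0,\dots,J$. Its answer therefore satisfies
$$|u_0-\theta|\le2\tau(J+1)=\alpha,$$
and the actual procedure gives the same answer.

**Sample size.** By (7), the number of records is
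$$2mMJ\le C\,m\,\alpha^{-2}J^3(\log k+J)\sqrt D.$$
In both theorems, (6) gives $J\le CL$. Under (A3), we have $D\le d+CL$, which proves Theorem 4.1.

Under (A4), the minimality of $J$ gives $2^J\le32(k+2)/(\tau^2\beta)$. Hence $D\le CL\{1+k/(s\alpha\beta)\}$. Since $\log k\le L$ in this case, Theorem 4.3 follows. ∎

## Appendix B Proof of Theorem 4.2

We use the following consequence of the information-theoretic lower bound of Steinke and Ullman (2015).

> There is an integer $C_0$ such that, for every $r\ge1$, no procedure using $r$ records is $(1/10,1/10)$-accurate for $C_0r^2$ adaptively chosen queries of order one, for all distributions on $\{0,1\}^{C_0r^2}$.

Suppose a procedure as in Theorem 4.2 uses $n$ records. Let $P_1$ be any distribution on $\{0,1\}^{d-1}$. Define $P$ by drawing $(1,y)$, with $y\sim P_1$, with probability $1/m$, and drawing the all-zero record otherwise.

Given a query $q$ of order one for $P_1$, define a query $f$ of order $m$ as follows. If the first record with leading bit $1$ is $(1,y)$, then $f=q(y)$. If there is no such record, then $f=0$. We have
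$$P^mf=p_m\,P_1q,\qquad p_m=1-(1-1/m)^m\ge1/2.$$

Simulating $n$ records from $P$ requires a $\mathrm{Binomial}(n,1/m)$ number of records from $P_1$. By Markov's inequality, this number exceeds $r=\lceil20n/m\rceil$ with probability at most $1/20$. Run the given procedure on the simulated sample and divide its answers by $p_m$, answering arbitrarily if more than $r$ records are needed. The result is $(1/10,1/10)$-accurate for $k$ queries of order one and uses $r$ records.

The quoted bound forces $C_0r^2>\min\{k,d-1\}$. Since $r\le20n/m+1$, the theorem follows once $\min\{k,d\}$ exceeds a sufficiently large constant. ∎

## Appendix C Proofs of the Corollaries

**Proof of Corollary 5.1.** List $\mathcal T$ as $v_1<\dots<v_r$. Write $G(i)=P^m(\phi\le v_i)$, with $G(0)=0$, and start from $i_-=0$ and $i_+=r$. While $i_+-i_->1$, submit $1\{\phi\le v_i\}$ for a middle index $i$, using Theorem 4.1 with $\alpha=1/8$. Set $i_+=i$ if the answer is at least $1/2$, and set $i_-=i$ otherwise.

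If all answers are accurate, then $G(i_-)\le5/8$ and $G(i_+)\ge3/8$ throughout. At the end, $v_{i_+}$ is an interquartile answer. At most $k\lceil\log_2r\rceil$ queries are used in total, which gives the upper bound.

For the converse, take a query $f$ of order $m'=\lfloor m/1600\rfloor$. Let $\phi$ be its average over $1600$ disjoint blocks, rounded to the nearest point of $\mathcal T$. The unrounded average has standard deviation at most $1/80$. By Chebyshev's inequality, $\phi$ is within $1/40+1/200<1/20$ of $P^{m'}f$ with probability at least $3/4$. Every interquartile answer is therefore within $1/20$ of $P^{m'}f$, and Theorem 4.2 applies with order $m'$. ∎

**Proof of Corollary 5.2.** If $m<\delta^{-2}$, replace $\phi$ by its average over $\lceil\delta^{-2}/m\rceil$ disjoint blocks. This preserves its expectation $\mu$. We may thus assume that $\phi$ has order $m'\in[m_*,2m_*]$ and sensitivity $1/m'$. The Efron–Stein inequality gives $\operatorname{var}\phi\le1/(4m')\le\delta^2/4$, so $\Pr(|\phi-\mu|\ge\delta)\le1/4$ on fresh data.

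For $v\in[0,1]$, the query
$$f_v=\min\{1,\max\{0,(\phi-v)/\delta\}\}$$
satisfies (A4) with $s=\delta m'$. Answer such queries by Theorem 4.3, with $\alpha=1/8$ and $\beta=1/20$. An accurate answer of at least $1/2$ implies $\Pr(\phi>v)\ge3/8$, and hence $\mu>v-\delta$. An accurate answer below $1/2$ implies $\Pr(\phi<v+\delta)\ge3/8$, and hence $\mu<v+2\delta$.

Bisection of $[0,1]$ with $\lceil\log_2(1/\delta)\rceil$ queries therefore yields $v_-<v_+\le v_-+\delta$ such that $v_--\delta<\mu<v_++2\delta$. Thus $|v_+-\mu|\le2\delta$. Substituting $k\lceil\log_2(1/\delta)\rceil$ queries into Theorem 4.3 gives the sample size. ∎

## Appendix D Enabling Lemmas

The first two lemmas bound a negative moment of an integral by a geometric mean. Inequalities of this form are called reverse hypercontractive (Borell, 1982; Mossel et al., 2013), and the passage from one coordinate to a product is standard in that theory. Our kernel must be constructed without knowing $P$, so it cannot resample from $P$ as the usual noise operator does. It uses a pair of observations and the reference measure instead.

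In these two lemmas, $R\ge0$, $0<\zeta\le1/3$, $D=R+\log(1/\zeta)$ and $\rho=1/(54D)$. Note that $D\ge1$ and $e^{-D}\le\zeta$.

**Lemma D.1.** *Let $h:\mathcal X\to\mathbb R$ be bounded and measurable. Suppose that $P\le e^RP_0$ or that $\sup h-\inf h\le R$. For independent $X,X'\sim P$, put*
$$A=\frac{1-\zeta}2\big(e^{h(X)}+e^{h(X')}\big)+\zeta P_0e^h.$$
*Then $EA^{-\rho}\le\exp(-\rho Ph+3\rho\zeta)$.*

**Proof.** Subtracting a constant from $h$, we may assume $Ph=0$. Either hypothesis gives $P_0e^h\ge e^{-R}Pe^h$. With Jensen's inequality, this yields
$$\zeta P_0e^h\ge e^{-D}Pe^h\ge e^{-D}. \tag{10}$$
If $Pe^h\ge e^D$, then $A\ge1$ and the claim follows. Otherwise,
$$b:=P(h-2D)_+\le Pe^{h-2D}\le e^{-D}\le\zeta.$$
The function $\tilde h=\min(h,2D)+b$ then satisfies $P\tilde h=0$, $\tilde h\le3D$ and $h\ge\tilde h-\zeta$. Put $Y=\tilde h(X)$, $Y'=\tilde h(X')$ and
$$U=\max\left\{\log\frac{e^Y+e^{Y'}}2,\,-D\right\}.$$
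By (10) and $1-\zeta\ge e^{-2\zeta}$, we have $A\ge e^{U-3\zeta}$. It suffices to prove $Ee^{-\rho U}\le1$.

Let $\psi(y)=\min(y^2,|y|)$. For $|y|\le1$,
$$\log\cosh(y/2)\ge\log(1+y^2/8)\ge y^2/9.$$
By convexity, $\log\cosh(y/2)\ge\psi(y)/9$ for all $y$. Also,
$$\log\frac{e^Y+e^{Y'}}2=\frac{Y+Y'}2+\log\cosh\frac{Y-Y'}2.$$
Since $EY=EY'=0$, Jensen's inequality in $Y'$ gives
$$EU\ge E\log\cosh(Y/2)\ge E\psi(Y)/9. \tag{11}$$

Next, $|U|\le3D$ and $|U|\le\max(|Y|,|Y'|)$. Therefore $U^2\le3D\psi(U)\le3D\{\psi(Y)+\psi(Y')\}$, and
$$EU^2\le6D\,E\psi(Y). \tag{12}$$
We have $|\rho U|\le1$, and $e^{-v}\le1-v+v^2$ for $|v|\le1$. Hence (11) and (12) give
$$Ee^{-\rho U}\le1-\rho\left(\tfrac19-6D\rho\right)E\psi(Y)=1.\qquad∎$$

**Lemma D.2.** *Let $H:\mathcal X^m\to\mathbb R$ be bounded and measurable. Suppose that $P\le e^RP_0$, or that changing one argument of $H$ changes its value by at most $R$. If $x\sim P^{2m}$, then*
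$$E\exp\big\{\rho\,(P^mH-\log\Pi_xe^H)\big\}\le e^{3\rho m\zeta}.$$

**Proof.** We use induction on $m$. The case $m=1$ is Lemma D.1. For $m>1$, let $x_-$ denote the last $m-1$ pairs, and define
$$h(z)=\log\Pi_{x_-}e^{H(z,\cdot)},\qquad \bar H(z)=P^{m-1}H(z,\cdot).$$
Under the second hypothesis, $\sup h-\inf h\le R$. So in either case Lemma D.1 applies to $h$ and the first pair, conditionally on $x_-$. It bounds the conditional expectation in question by
$$e^{3\rho\zeta}\exp\{\rho P(\bar H-h)\}\le e^{3\rho\zeta}\int e^{\rho\{\bar H(z)-h(z)\}}\,P(dz),$$
where the last step is Jensen's inequality. For each fixed $z$, the induction hypothesis for $H(z,\cdot)$ bounds the expectation of the integrand over $x_-$ by $e^{3\rho(m-1)\zeta}$. Fubini's theorem completes the proof. ∎

The final lemma says that the information disclosed about a subset is controlled by the number of heads. It is a relative entropy form of the sparse vector principle (Dwork et al., 2009; Cohen and Lyu, 2023).

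**Lemma D.3.** *In the augmented experiment of Appendix A, let $x$ be a subset at level $j\in\{1,\dots,J\}$. Let $T'$ be the outcome string obtained when $x$ is replaced by an independent copy. If $\varepsilon=1/(M\lambda)\le1$, then*
$$\mathrm{KL}\big(\mathcal L(x,T)\,\big\|\,\mathcal L(x,T')\big)\le2\varepsilon^2E(B_{j-1}+B_j),$$
*where $\mathcal L$ denotes the joint law.*

**Proof.** Let $\Lambda(a)=\log(1+e^a)$ and $p(a)=\Lambda'(a)$. If $|w-a|\le1$, then $\Lambda''(w)\le p(w)\le e\,p(a)$. For $|a-b|\le\varepsilon$, Taylor's theorem therefore gives
$$\mathrm{KL}\big(\mathrm{Ber}(p(a))\,\|\,\mathrm{Ber}(p(b))\big)=\Lambda(b)-\Lambda(a)-\Lambda'(a)(b-a)\le2\varepsilon^2p(a). \tag{13}$$

Condition on the whole sample and on the replacement subset. After a common prefix of outcomes, the two experiments have the same query, tilts and next comparison. Their estimates agree at every level other than $j$. At level $j$ they differ by at most $1/M$, because each summand in (3) lies in $[0,1]$.

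By (4), the log odds of heads thus differ by at most $\varepsilon$ for comparisons of type $j-1$ or $j$, and agree for all other comparisons. The chain rule for relative entropy and (13) bound the conditional divergence of $T$ from $T'$ by $2\varepsilon^2$ times the expected sum of the head probabilities over comparisons of these two types. This expectation is taken in the original experiment, so it equals the conditional expectation of $B_{j-1}+B_j$.

Finally, average over the sample and the replacement subset, and discard all variables except $x$ and the outcome string. Discarding variables cannot increase relative entropy. ∎
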